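# Finite-time blow-up of smooth Schrödinger maps in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Landau–Lifshitz (Schrödinger map) equation $\partial_tu=u\times\Delta u$ has smooth finite-energy solutions that blow up in finite time, in every dimension $d\ge3$. The data differ from a constant by an $H^\infty$ function, and their energy can be arbitrarily small. Every rate $\|\nabla u(t)\|_\infty\asymp|t|^{-\ell}$, $\ell=1,2,\dots$, occurs. The blow-up set is a point if $d=3$, and any prescribed nonempty compact subset of $\mathbb R^{d-3}$ if $d\geq4$.

## 1. Introduction

We study
$$\partial_tu=u\times\Delta u,\qquad u(t,\cdot):\mathbb R^d\to\mathbb S^2. \tag{1.1}$$
Let $e=(0,0,-1)$, and let $H_e^\infty$ be the set of maps $u:\mathbb R^d\to\mathbb S^2$ with $u-e\in H^k$ for all $k$.

### Previous results

The only result about (1.1) that we use is local well-posedness [SSB, DW1, M], in the form used in [BIK].

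**(LWP)** *There is an integer $k_0=k_0(d)$ such that each $u_0\in H_e^\infty$ generates a unique solution $u\in C([-T,T];H_e^\infty)$, with $T>0$ depending only on an upper bound for $\|u_0-e\|_{H^{k_0}}$.*

Bejenaru, Ionescu, Kenig and Tataru [BIKT] proved that for $d\ge2$ the solution is global if $\|u_0-e\|_{\dot H^{d/2}}$ is small.

In dimension two, finite-time blow-up was constructed by Merle, Raphaël and Rodnianski [MRR], by Perelman [P], and recently, with quantized rates, by Jendrej, Xu, Yuan and Zhao [JXYZ]. These solutions have equivariance index one. For index $m\ge2$ there is no equivariant blow-up near the harmonic maps [GNT, BPT].

For $d\ge3$, blow-up is known with Gilbert damping in dimensions three and four [DW2], where the equation is parabolic. There are also self-similar solutions with target $\mathbb{CP}^n$ [DTZ]. A two-dimensional solution of (1.1), viewed on $\mathbb R^d$, has infinite energy, and there is no finite speed of propagation with which to truncate it. Whether smooth finite-energy solutions of (1.1) can blow up when $d\geq 3$ is recorded as open in [D]. To my knowledge it has remained open, including in the physical dimension three.

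### The result

Write $x=(\zeta,z,\eta)\in\mathbb C\times\mathbb R\times\mathbb R^{d-3}$. For $(p,q)\in\mathbb C^2\setminus\{0\}$ put
$$\Pi(p,q)=\frac{(2p\bar q,\ |q|^2-|p|^2)}{|p|^2+|q|^2}\in\mathbb S^2\subset\mathbb C\times\mathbb R .$$
This is the point with stereographic coordinate $p/q$. A map is *$m$-equivariant* if rotating $\zeta$ by $\phi$ rotates its value by $m\phi$ about the vertical axis.

**Theorem 1.** *Let $d\ge3$, $m\ge2$ and $\ell\ge1$ be integers. Let $K\subset\mathbb R^{d-3}$ be nonempty and compact, and put $\Sigma=\{0\}\times\{0\}\times K$, so that $\Sigma=\{0\}$ if $d=3$. There are $T<0$ and an $m$-equivariant solution $u\in C([T,0);H_e^\infty)$ of (1.1) with the following properties.*

1. *$\|\nabla u(t)\|_{L^\infty}\asymp|t|^{-\ell}$ as $t\uparrow0$.*
2. *Let $\lambda(t)=\frac{(2\ell)!}{\ell!}|t|^\ell$. For every $\eta\in K$, locally uniformly in $\xi\in\mathbb C$,*
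$$u(t,\lambda(t)\xi,0,\eta)\longrightarrow\Pi\big((-i)^{\ell m},\bar\xi^{\,m}\big)\qquad(t\uparrow0).$$
3. *$u$ extends smoothly to $[T,0]\times(\mathbb R^d\setminus\Sigma)$.*

*In particular, $u$ blows up at time $0$ exactly on $\Sigma$.*

The scaling $u(t/\mu^2,x/\mu)$ with $\mu\to0$ shows that the exponent $d/2$ in [BIKT] cannot be lowered.

**Corollary 2.** *If $d\ge3$ and $0\le r<d/2$, there are blow-up data in $H_e^\infty$ with $\|u_0-e\|_{H^r}$ arbitrarily small. In particular, their energy can be arbitrarily small.*

We make no claim about the stability of these solutions.

### Method

We use the scheme that Liu and Zhang [LZ], following [CMZ, CHM], applied to a non-conservative fourth-order Schrödinger equation:

* Take an explicit singular solution of a reduced equation, and shift its blow-up time by a high power of a function vanishing on $K$.
* Refine it by variation of parameters until the error beats the polynomial loss in a backward energy estimate.
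* Obtain spatial regularity by differentiating in time, as in Kato [K].

Two observations make this scheme work for the quasilinear Hamiltonian equation (1.1).

First, consider a tube of harmonic maps $\Pi(c(t,z)^m,\bar\zeta^m)$. Its complex scale $c$ obeys, to leading order, the *free* equation $ic_t+c_{zz}=0$. The solution $c=z^2+2it$ vanishes at one point of space-time, where the tube pinches. For $d=3$, $m=2$, $\ell=1$, our first approximation has stereographic coordinate
$$\frac{(z^2+2it)^2+2z^2|\zeta|^2}{\bar\zeta^{\,2}}.$$

Second, growth in the energy estimates is governed by the failure of $u$ to be conformal. For the tube this is $O(1/|t|)$, although $|\nabla u|^2$ is much larger.

Concentrating a lower-dimensional bubble at an isolated point has a precedent for the heat equation in [CMR]. Alternating inner and outer corrections is in the spirit of [KST, P].

Throughout, $\chi:\mathbb R\to[0,1]$ is smooth, equals $1$ on $(-\infty,\frac12]$, and vanishes on $[1,\infty)$. We write
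$$\mathcal E(U)=\partial_tU-U\times\Delta U.$$

## 2. From approximate to exact solutions

Identify $T_u\mathbb S^2$ with $\mathbb C$ by an oriented orthonormal frame, and let $\psi_j\in\mathbb C$ represent $\partial_ju$. Define
$$\mathcal H(u)=\Big|\sum_j\psi_j^2\Big|=\sqrt2\,\Big|\sum_j\partial_ju\otimes\partial_ju-\tfrac12|\nabla u|^2(I-u\otimes u)\Big|,$$
where the last norm is the Frobenius norm. The second formula shows that, if $|\nabla(u-U)|\le1$,
$$|\mathcal H(u)-\mathcal H(U)|\lesssim(1+|\nabla U|)^2\big(|u-U|+|\nabla(u-U)|\big). \tag{2.1}$$

**Proposition 3.** *Let $U\in C^1([T_0,0);H_e^\infty)$ satisfy, for all $k$ and $N$,*
$$\|U-e\|_{H^k}\le C_k|t|^{-C_k},\qquad\|\mathcal H(U)\|_\infty\le\frac C{|t|},\qquad\|\mathcal E(U)\|_2\le C_N|t|^N.$$
*Then there are $T<0$ and a solution $u\in C([T,0);H_e^\infty)$ of (1.1) with $\|u-U\|_{H^k}\le C_{k,N}|t|^N$ for all $k,N$. If $U$ is $m$-equivariant, so is $u$.*

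We need two lemmas. Three tangent vectors to $\mathbb S^2$ are linearly dependent. Hence, for $a\perp u$ and any $V,W\in\mathbb R^3$,
$$\det(V,a,W)=(u\cdot W)\det(V,a,u)+(u\cdot V)\det(u,a,W). \tag{2.2}$$
The first lemma is an extrinsic form of a structure visible in the linearized equation in [BIKT, §2].

**Lemma 4.** *Let $u\in H_e^\infty$, $V\in H^\infty(\mathbb R^d;\mathbb R^3)$ and $\beta=u\cdot V$. Then*
$$\Big|\int V\cdot(u\times\Delta V)\Big|\le\tfrac12\|\mathcal H(u)\|_\infty\|V\|_2^2+C\|\nabla u\|_{W^{1,\infty}}\|V\|_2\|\beta\|_{H^1}.$$

*Proof.* The integral equals $-\sum_j\int\det(V,\partial_ju,\partial_jV)$. By (2.2),
$$\det(V,\partial_ju,\partial_jV)=(\partial_j\beta-V\cdot\partial_ju)\det(V,\partial_ju,u)+\beta\det(u,\partial_ju,\partial_jV).$$
Integrate the last term by parts. All terms containing $\beta$ then obey the stated bound. If $\xi\in\mathbb C$ represents the tangential part of $V$, the remaining integrand is
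$$\sum_j\operatorname{Re}(\bar\xi\psi_j)\operatorname{Im}(\bar\xi\psi_j)=\tfrac12\operatorname{Im}\Big(\bar\xi^2\sum_j\psi_j^2\Big).\qquad\square$$

Suppose $u$ solves (1.1), $\tilde u$ is sphere-valued, and $v=u-\tilde u$. Then $v_t=u\times\Delta v+v\times\Delta\tilde u-\mathcal E(\tilde u)$ and $u\cdot v=|v|^2/2$. Lemma 4 gives, for almost every $t$,
$$\Big|\frac d{dt}\|v\|_2\Big|\le\Big(\|\mathcal H(u)\|_\infty+C\|\nabla u\|_{W^{1,\infty}}\|v\|_{W^{1,\infty}}\Big)\|v\|_2+\|\mathcal E(\tilde u)\|_2. \tag{2.3}$$

**Lemma 5.** *Let $u\in C(I;H_e^\infty)$ solve (1.1), with $|I|\le1$. Suppose $B\ge2$ and*
$$\sup_I\big(\|u-e\|_2+\|\nabla u\|_{W^{2,\infty}}\big)\le B,\qquad\exp\int_I\|\mathcal H(u)\|_\infty\,dt\le B.$$
*Then for $k\ge3$ and $t,t'\in I$,*
$$\|u(t)-e\|_{H^{2k}}\le C_kB^{C_k}\big(1+\|u(t')-e\|_{H^{2k}}\big).$$

*Proof.* Put $\Lambda=1+\|u-e\|_{H^{2k}}$. Call an expression *minor* if it is a finite linear combination of products of components of $u$ and of one or more derivatives $\partial_x^{\alpha_i}u$, with
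$$1\le|\alpha_i|\le2k-1,\qquad\sum_i|\alpha_i|\le2k+2.$$
A minor expression has $L^2$ norm
$$\lesssim B^C\|u-e\|_{H^{2k-1}}\lesssim B^C\Lambda^{1-1/(2k)}. \tag{2.4}$$
The first bound is immediate if at most one factor has order $\ge4$. Otherwise, apply the Gagliardo–Nirenberg product inequality
$$\Big\|\prod_{i=1}^p\partial^{\gamma_i}f\Big\|_2\lesssim\|f\|_\infty^{p-1}\|f\|_{H^{\sum|\gamma_i|}}$$
to the factors of order $\ge4$, with $f=\nabla^3u$ and $\sum|\gamma_i|\le2k-4$. The second bound is interpolation.

Let $V=\partial_t^ku$ and $W=\Delta\partial_t^{k-1}u$. By induction from (1.1), $\partial_t^ju-(u\times)^j\Delta^ju$ is a sum of products in which $2j$ derivatives fall on at least two factors. Hence
$$V=(u\times)^k\Delta^ku+\text{minor},\qquad W=(u\times)^{k-1}\Delta^ku+\text{minor}.$$
In particular $u\cdot W$ is minor. Differentiating $|u|^2=1$ shows that $u\cdot\Delta^ku$ is minor, and that
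$$\beta=u\cdot V=-\frac12\sum_{j=1}^{k-1}\binom kj\partial_t^ju\cdot\partial_t^{k-j}u$$
and $\nabla\beta$ are minor. By (2.4) and Young's inequality,
$$\|V\|_2+\|W\|_2\lesssim\Lambda+B^C,\qquad\Lambda\lesssim\|V\|_2+B^C. \tag{2.5}$$

Differentiating (1.1) $k$ times in $t$ gives
$$V_t=u\times\Delta V+V\times\Delta u+k\,u_t\times W+\text{minor}.$$
Pair this with $V$. The first term is estimated by Lemma 4, and the second vanishes. By (2.2), the third is pointwise at most $k|u_t|(|u\cdot W||V|+|\beta||W|)$. Thus $y=1+\|V\|_2^2$ satisfies
$$|y'|\le\|\mathcal H(u)\|_\infty\,y+CB^Cy^{1-1/(4k)}.$$
Apply Gronwall's inequality to $y^{1/(4k)}$ and use (2.5). $\square$

*Proof of Proposition 3.* We compare consecutive backward solutions by interpolation, as in Bona–Smith [BS]. We may assume $k_0>d/2+3$.

By (2.1) and the hypotheses, there are $M,A\ge1$ with the following property for small $|t|$. If sphere-valued maps $u,\tilde u$ both lie within $|t|^M$ of $U(t)$ in $H^{k_0}$, then the coefficient of $\|v\|_2$ in (2.3) is at most $A/|t|$.

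Let $t_n=-2^{-n}$ and $T=t_{n_0}$, with $n_0$ large. We construct continuous maps $u_n:[T,0)\to H_e^\infty$, $n\ge n_0$, which equal $U$ on $[t_n,0)$, solve (1.1) on $[T,t_n]$, and satisfy
$$\|u_{n+1}(t)-u_n(t)\|_{H^{k_0}}\le|t_{n+2}|^M. \tag{2.6}$$

Start with $u_{n_0}=U$. Given $u_{n_0},\dots,u_n$, let $u_{n+1}$ be the backward solution with value $U(t_{n+1})$ at $t_{n+1}$. Let $I=[t_*,t_{n+1}]\subset[T,0)$ be an interval on which it exists and (2.6) holds. The difference $u_{j+1}-u_j$ vanishes for $t\ge t_{j+1}$, and
$$\sum_{j:\,t_{j+1}>t}|t_{j+2}|^M\le|t|^M.$$
So $u_n$ lies within $|t|^M$ of $U(t)$ on $[T,0)$, and so does $u_{n+1}$ on $I$. By (2.3),
$$\sup_I\|u_{n+1}-u_n\|_2\le|t_{n+1}|^{-A}\int_{t_n}^{t_{n+1}}\|\mathcal E(U)\|_2\,dt\le C_N2^{-nN}\quad\text{for all }N.$$

Lemma 5 applies with $B=C2^{Cn}$ to $u_{n+1}$ on $I$ and to $u_n$ on $[T,t_n]$. Together with the bounds on $U$, it gives
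$$\sup_I\big(\|u_{n+1}-e\|_{H^{2k}}+\|u_n-e\|_{H^{2k}}\big)\le C_k2^{C_kn}.$$
By interpolation,
$$\sup_I\|u_{n+1}-u_n\|_{H^k}\le C_{k,N}2^{-nN}\quad\text{for all }k,N. \tag{2.7}$$
The constants do not depend on $n$, $n_0$ or $I$. For large $n_0$, (2.7) strictly improves (2.6). By continuity and (LWP) we can take $t_*=T$, which closes the induction.

By (2.7), the series $u=U+\sum_n(u_{n+1}-u_n)$ converges in every $H^k$, and its sum solves (1.1). Only terms with $2^{-n-1}<|t|$ contribute at time $t$, which gives the stated bound. Equivariance follows from uniqueness. $\square$

## 3. The ansatz

### The equation in coordinates

Choose $Z\in C^\infty(\mathbb R^{d-3};[0,1])$ that vanishes exactly on $K$ and equals $1$ outside a compact set. If $d=3$, take $Z=0$ and ignore $\eta$. Put
$$\tau=t-Z(\eta)^4,\qquad s=|\zeta|^2,\qquad\mathcal D=\nabla_\eta-4Z^3\nabla Z\,\partial_\tau .$$
Thus $\mathcal D$ is the $\eta$-gradient at fixed $t$, written in the variables $(\tau,z,s,\eta)$.

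In the stereographic coordinate $w$, equation (1.1) and the quantity $\mathcal H$ read
$$iw_t+\Delta w=\frac{2\bar w}{1+|w|^2}\nabla w\cdot\nabla w,\qquad\mathcal H=\frac{4|\nabla w\cdot\nabla w|}{(1+|w|^2)^2},$$
where the dot product is complex bilinear. We take $w=g(\tau,z,s,\eta)/\bar\zeta^m$ and define
$$\begin{aligned}
Pg&=ig_\tau+g_{zz}+4sg_{ss}+4(1-m)g_s,\\
Q(g,h)&=4sg_sh_s-2m(gh_s+g_sh)+g_zh_z,\\
\widetilde Q(g,h)&=Q(g,h)+\mathcal Dg\cdot\mathcal Dh,\\
D(g)&=s^m+|g|^2,\qquad F(g)=2\bar g/D(g),\\
\mathcal N(g)&=Pg+\mathcal D\cdot\mathcal Dg-F(g)\widetilde Q(g,g).
\end{aligned}$$
We have $\Delta\bar\zeta^{-m}=0$ for $\zeta\ne0$, and $\nabla\bar\zeta\cdot\nabla\bar\zeta=0$. It follows that $U=\Pi(g,\bar\zeta^m)$ satisfies
$$\mathcal E(U)=d\Pi_{(g,\bar\zeta^m)}\big(-i\mathcal N(g),0\big),\qquad\mathcal H(U)=\frac{4s^m|\widetilde Q(g,g)|}{D(g)^2}. \tag{3.1}$$
If $g$ is smooth up to $s=0$ and $D(g)>0$, then $U$ is smooth and (3.1) also holds at $\zeta=0$.

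### The first approximation

For any function $c(\tau,z)$, set
$$G(c)=c^m+\frac m4\,s\,c^{m-2}c_z^2 .$$
Direct substitution gives the two identities on which the construction rests:
$$PG(c)\big|_{s=0}=mc^{m-1}(ic_\tau+c_{zz}),\qquad Q(G(c),G(c))\big|_{s=0}=0. \tag{3.2}$$

From now on we fix
$$c=\sum_{k=0}^\ell\frac{(2\ell)!}{k!\,(2\ell-2k)!}(i\tau)^kz^{2\ell-2k}=\prod_{j=1}^\ell(z^2+i\alpha_j\tau),\qquad g_0=G(c).$$
The numbers $\pm\frac12\sqrt{\alpha_j}$ are the zeros of the Hermite polynomial $H_{2\ell}$, so $\alpha_j>0$. Therefore
$$ic_\tau+c_{zz}=0,\qquad|c|\asymp\rho^{2\ell},\qquad\text{where }\rho=(\tau^2+z^4)^{1/4}.$$
Give $\tau,z,s$ the degrees $2,1,2$. Then $g_0$ is a homogeneous polynomial of degree $a_0=2\ell m$.

### Symbol classes

On $\{\tau\le0,\ s\ge0\}$ define
$$R=(\tau^2+z^4+s^2)^{1/4},\qquad\sigma=s+R^{4\ell},\qquad\theta=\sigma/R^2,\qquad\kappa=4\ell-2.$$
For $R\le1$ we have $R^\kappa\le\theta\le2$. Note that $2a_0-2m=m\kappa$.

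In Sections 3–5, functions are smooth on $0<R\le R_0$, for some $R_0<1$ that may depend on the function. Only their behaviour as $R\to0$ matters.

Let $S^{a,b}$ be the class of functions $f(\tau,z,s)$ satisfying, for all $i,j,k\geq 0$,
$$|\partial_\tau^i\partial_z^j\partial_s^kf|\le C_{ijk}\,R^{a-2i-j}\,\theta^b\,\sigma^{-k}.$$
These classes decrease in each index, and indices add under multiplication. We have $R^a\theta^b\in S^{a,b}$, $s\in S^{2,1}$ and $\partial_sS^{a,b}\subset S^{a-2,b-1}$. If $f\in S^{a,b}$ and $|f|\gtrsim R^a\theta^b$, then $1/f\in S^{-a,-b}$. Since $R^\kappa\le\theta$,
$$S^{a+\kappa\mu,\,b-\mu}\subset S^{a,b}\qquad(\mu\ge0). \tag{3.3}$$

We also use
$$X^{a,b}=\{h\in S^{a,b}:\ h_s\in S^{a-2,b}\}\supset S^{a,b+1}.$$
From the definitions,
$$P:X^{a,b}\to S^{a-2,b},\qquad Q:X^{a,b}\times X^{a',b'}\to S^{a+a'-2,\,b+b'}.$$

Clearly $g_0\in X^{a_0,0}$. By (3.2), the homogeneous polynomials $Pg_0$ and $Q_0=Q(g_0,g_0)$ are divisible by $s$. Hence
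$$Pg_0\in S^{a_0-2,1},\qquad Q_0\in S^{2a_0-2,1}. \tag{3.4}$$

Next, $D_0=D(g_0)\asymp\sigma^m$ for small $R$. This is clear when $s\ge R^{4\ell}$, and otherwise follows from $|g_0|\asymp R^{a_0}$. With $F_0=F(g_0)$ we obtain
$$D_0^{-1}\in S^{-2a_0+m\kappa,\,-m}\subset S^{-2a_0,0},\qquad F_0\in S^{-a_0+m\kappa,\,-m}\subset S^{-a_0,0}. \tag{3.5}$$
The differential of $F$ at $g_0$ is $F_0'h=2(s^m\bar h-\bar g_0^2h)/D_0^2$. Its coefficients lie in the same class as $D_0^{-1}$.

The linearization of $\mathcal N$ at $g_0$, without the terms containing $\mathcal D$, is the real-linear operator
$$Lh=Ph-2F_0Q(g_0,h)-Q_0F_0'h.$$
By (3.4) and (3.5),
$$L:X^{a,b}\to S^{a-2,b},\qquad L-P:X^{a,b}\to S^{a-2+m\kappa,\,b-m}. \tag{3.6}$$

## 4. The linearized equation

**Proposition 6.** *If $a\in\mathbb R\setminus\mathbb Z$ and $E\in S^{a-2,1/2}$, there is $h\in X^{a,1/2}$ with $Lh-E\in S^{a-1,1/2}$.*

The proof first removes the error near the tube by solving ordinary differential equations in $s$. It then removes what is left by solving a free Schrödinger equation.

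### The free equation

On $\{\tau\le0\}\times\mathbb R^n$ write $\rho=(\tau^2+|y|^4)^{1/4}$. Let $\mathcal T^a(\mathbb R^n)$ be the class of functions, smooth for small $\rho>0$, with
$$|\partial_\tau^i\partial_y^\alpha f|\le C_{i\alpha}\,\rho^{a-2i-|\alpha|}.$$

**Lemma 7.** *If $a\notin\mathbb Z$ and $\Phi\in\mathcal T^{a-2}$, there is $f\in\mathcal T^a$ with $(i\partial_\tau+\Delta)f=\Phi$ for small $\rho>0$. It can be chosen to share any rotational symmetry of $\Phi$.*

*Proof.* A dyadic partition of unity gives, near the origin,
$$\Phi=\sum_{j\ge j_0}2^{-j(a-2)}\Phi_j(4^j\tau,2^jy),$$
where the $\Phi_j$ are bounded in $C^\infty$ and supported in $\frac14\le\rho\le1$. Put
$$f_j(\tau)=-i\int_{-\infty}^\tau e^{i(\tau-\tau')\Delta}\Phi_j(\tau')\,d\tau'\qquad(\tau\le0).$$
These functions vanish for $\tau\le-1$. On $[-1,0]$, they and their $\tau$-derivatives are Schwartz in $y$, uniformly in $j$.

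Let $p_j$ be the part of the Taylor series of $f_j$ at the origin of parabolic degree less than $a$. Since $\Phi_j$ vanishes near the origin, $(i\partial_\tau+\Delta)p_j=0$. Let $\delta=\operatorname{dist}(a,\mathbb Z)$. For any derivative $\partial$ of parabolic order $q$,
$$|\partial(f_j-p_j)|\lesssim\rho^{a-q}\min(\rho^\delta,\rho^{-\delta})$$
uniformly in $j$. For $\rho\le1$ this is Taylor's theorem. For $\rho\ge1$ it follows from the decay of $f_j$ and the degree of $p_j$. Therefore
$$f=\sum_{j\ge j_0}2^{-ja}(f_j-p_j)(4^j\tau,2^jy)$$
converges with all derivatives for $\rho>0$, and has the required properties. $\square$

### The correction near the tube

**Lemma 8.** *Let $a\notin\mathbb Z$, $b\in\{\frac12,\frac32,\dots\}$ and $E\in S^{a-2,b}$. There is $h\in X^{a,b}$ with $Lh-E\in S^{a-2,b+1}$.*

*Proof.* Until the last step we work in the region $s\le\rho^2$. There $R\asymp\rho$ and $\sigma\asymp\hat\sigma(s):=s+\rho^{4\ell}$. Let $\chi_*=\chi(s/\rho^2)\in X^{0,0}$.

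*Step 1: the leading operator.* Put $D_1=s^m+|c|^{2m}$, $W=s^m/D_1^2$ and
$$L_0h=\frac4W\,\partial_s(sWh_s)=4sh_{ss}+4(1-m)h_s+8m\frac{|c|^{2m}}{D_1}h_s .$$
Then
$$\begin{aligned}(L-L_0)h={}&ih_\tau+h_{zz}-2F_0\big(4sg_{0,s}h_s-2mg_{0,s}h+g_{0,z}h_z\big)\\&-Q_0F_0'h+8m\frac{s^m(|g_0|^2-|c|^{2m})}{D_0D_1}\,h_s .\end{aligned}$$
The coefficient of $h_s$ in the last term lies in $S^{m\kappa,1-m}\subset S^{0,1}$. With (3.4) and (3.5), this gives
$$L-L_0:\ S^{a,b+1}\to S^{a-2,b+1}. \tag{4.1}$$

*Step 2: the average.* Since $b$ is not an integer, $b\ne m-1$. If $b>m-1$, set $E^\circ=0$. If $b<m-1$, set
$$E^\circ(\tau,z)=\frac{\int_0^\infty\chi_*WE\,ds}{\int_0^\infty\chi_*W\,ds}.$$
In this case $\int_0^\infty\hat\sigma^{b-m}ds\asymp\rho^{4\ell(b-m+1)}$, so the numerator lies in $\mathcal T^{a-2-2b+4\ell(b-m+1)}(\mathbb R)$. Since $m\ge2$, the denominator lies in $\mathcal T^{4\ell(1-m)}(\mathbb R)$ and is comparable to $\rho^{4\ell(1-m)}$.

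Put $a'=a+\kappa b$. This is not an integer, because $\kappa$ is even. In both cases,
$$E^\circ\in\mathcal T^{a'-2}(\mathbb R)\subset S^{a'-2,0}\subset S^{a-2,b}.$$

*Step 3: removing the average by varying $c$.* Lemma 7 gives $\gamma\in\mathcal T^{a'-2\ell(m-1)}(\mathbb R)$ with
$$mc^{m-1}(i\gamma_\tau+\gamma_{zz})=E^\circ.$$
Set
$$h^\sharp=\frac d{d\epsilon}G(c+\epsilon\gamma)\Big|_{\epsilon=0}\in\mathcal T^{a'}+s\,\mathcal T^{a'-2}\subset X^{a',0}\subset X^{a,b}.$$
Differentiating (3.2) in $\epsilon$ shows that $Ph^\sharp-E^\circ$ and $Q(g_0,h^\sharp)$ vanish at $s=0$. Both are polynomials in $s$, so they lie in $S^{a'-2,1}$ and $S^{a_0+a'-2,1}$ respectively. By (3.3)–(3.5),
$$Lh^\sharp-E^\circ\in S^{a'-2,1}\subset S^{a-2,b+1}. \tag{4.2}$$

*Step 4: variation of parameters.* Let $f=\chi_*(E-E^\circ)/D_1^2$, extended by zero for $s\geq\rho^2$. Then
$$|\partial_\tau^i\partial_z^j\partial_s^kf|\lesssim\rho^{a-2-2b-2i-j}\,\hat\sigma(s)^{b-2m-k}. \tag{4.3}$$
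Suppressing $(\tau,z)$, define $h^\flat$ by
$$h^\flat(0)=0,\qquad\partial_sh^\flat=\tfrac14D_1^2J,\qquad J(s)=\int_0^1\mu^mf(\mu s)\,d\mu.$$
Then $L_0h^\flat=\chi_*(E-E^\circ)$. We claim that $J$ also satisfies (4.3).

Differentiate under the integral and use $\mu\hat\sigma(s)\le\hat\sigma(\mu s)\le\hat\sigma(s)$. This gives (4.3) for $J$, with the additional factor
$$\int_0^1\mu^{m+\min(b-2m,0)}\,d\mu,$$
which is finite if $b>m-1$.

Now let $b<m-1$. For $s\le\rho^{4\ell}$ the claim holds because $\hat\sigma(\mu s)\asymp\hat\sigma(s)$. For $s\ge\rho^{4\ell}$, we use $\int_0^\infty s^mf\,ds=0$, which holds by the choice of $E^\circ$. It gives
$$J(s)=-\int_1^\infty\mu^mf(\mu s)\,d\mu.$$
Here $\hat\sigma(\mu s)\asymp\mu\hat\sigma(s)$, so the additional factor is $\int_1^\infty\mu^{b-m}d\mu<\infty$. This proves the claim.

It follows that $\partial_sh^\flat\in S^{a-2,b}$. Integrating in $s$ gives $h^\flat\in S^{a,b+1}$.

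*Step 5: conclusion.* Take $h=\chi_*(h^\sharp+h^\flat)\in X^{a,b}$. Where $s\le\rho^2/2$,
$$Lh-E=(L-L_0)h^\flat+(Lh^\sharp-E^\circ),$$
and (4.1) and (4.2) apply. Where $s\ge\rho^2/2$ we have $\theta\asymp1$, so (3.6) suffices. $\square$

### Proof of Proposition 6

Iterating Lemma 8 gives $h_j\in X^{a,j+1/2}$, $j\geq0$, with
$$L\sum_{j<n}h_j-E\in S^{a-2,\,n+1/2}\quad\text{for all }n.$$

We sum by Borel's method. As $\epsilon\to0$, the functions $\chi(\theta/\epsilon)$ stay bounded in $S^{0,0}$, and they are supported in $R^\kappa\le\theta\le\epsilon$. So $\chi(\theta/\epsilon)h_j\to0$ in $S^{a,j-1/2}$. Also $(1-\chi(\theta/\epsilon))h_j\in S^{a,b}$ for every $b$. If $\epsilon_j\to0$ fast enough, $h^{\rm in}=\sum_j\chi(\theta/\epsilon_j)h_j$ therefore satisfies
$$h^{\rm in}-\sum_{j<n}h_j\in S^{a,n+1/2}\subset X^{a,n-1/2}\quad\text{for all }n.$$
Thus $h^{\rm in}\in X^{a,1/2}$. By (3.6), $E_1=E-Lh^{\rm in}$ lies in $S^{a-2,b}$ for every $b$.

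The piece $\chi(s/R^{4\ell})E_1$ is supported where $\theta\le2R^\kappa$. It lies in every class $S^{N,N}$ and can be left as an error. On the support of the other piece, $s\asymp\sigma$. Hence
$$\Phi=s^{-m}\big(1-\chi(s/R^{4\ell})\big)E_1\in\bigcap_bS^{a-2m-2,\,b}.$$
In particular, each $s$-derivative of $\Phi$ costs only $R^{-2}$. Substituting $s=|Y|^2$ with $Y\in\mathbb R^{2m+2}$, we get $\Phi\in\mathcal T^{a-2m-2}(\mathbb R^{2m+3})$ in the variables $(z,Y)$.

Lemma 7 gives $f\in\mathcal T^{a-2m}$, radial in $Y$, with
$$if_\tau+f_{zz}+4sf_{ss}+4(m+1)f_s=\Phi .$$
As a function of $(\tau,z,s)$, $f$ lies in $S^{a-2m,0}$. To see this for $r=|Y|\le\rho(\tau,z)$, iterate the identity
$$\frac1{2r}f_r=\frac12\int_0^1f_{rr}(\mu r)\,d\mu,$$
valid for smooth even functions of $r$. For $r\ge\rho(\tau,z)$, use $\partial_s=(2r)^{-1}\partial_r$ directly.

Set $h^{\rm out}=s^mf\in S^{a,m}\subset X^{a,m-1}\subset X^{a,1/2}$. A direct calculation gives $Ph^{\rm out}=s^m\Phi$. By (3.6) and (3.3),
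$$(L-P)h^{\rm out}\in S^{a-2+m\kappa,\,-1}\subset S^{a-2+(m-3/2)\kappa,\,1/2}\subset S^{a-1,1/2},$$
because $m\ge2$ and $\kappa\ge2$. Take $h=h^{\rm in}+h^{\rm out}$. $\square$

## 5. Refinement to infinite order

We now restore the variable $\eta$ and work in the region $t\le0$, that is, $\tau\le-Z(\eta)^4$. There $Z\le R^{1/2}$, and $\eta$ stays in a compact set because $R_0<1$.

Let $\mathcal B^\nu$ be the class of smooth functions on this region with
$$|\partial_\tau^i\partial_z^j\partial_s^k\partial_\eta^\alpha f|\le C_{ijk\alpha}\,R^{\nu-2i-j-|\alpha|/2}\sigma^{-k}.$$
Then $Z\in\mathcal B^{1/2}$ and $S^{\nu,0}\subset\mathcal B^\nu$. Define the weight
$$\omega=R^{2\ell(m-1)}\sigma^{1/2}=R^{a_1}\theta^{1/2},\qquad a_1=a_0-\kappa/2\in\mathbb Z .$$
We have $\omega S^{\nu,0}=S^{a_1+\nu,1/2}$ and
$$\omega^2/D_0\in S^{(m-1)\kappa,\,1-m}\subset S^{0,0}. \tag{5.1}$$

**Proposition 9.** *There is a function $g$ with*
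$$g-g_0\in\omega\mathcal B^{3/4},\qquad\partial_s(g-g_0)\in\omega\mathcal B^{-5/4},\qquad\mathcal N(g)\in\bigcap_N\mathcal B^N.$$

*Proof.* *Step 1: functions with expansions.* Call a function *elementary of order $\nu$* if it is a finite sum of terms
$$Z^p\phi(\eta)f(\tau,z,s),$$
where $p\ge0$ is an integer, $\phi$ is smooth and real, and $f\in S^{\nu-p/2,0}$. Let $\mathcal A^\nu\subset\mathcal B^\nu$ consist of those $f$ for which there are elementary $f_j$ of order $\nu+j/2$ with
$$f-\sum_{0\le j<n}f_j\in\mathcal B^{\nu+n/2}\quad\text{for every }n.$$

The following rules hold for elementary functions and for the classes $\mathcal B^\nu$, and hence for the classes $\mathcal A^\nu$:

* Orders add under multiplication, and conjugation preserves them.
* The operators $\partial_\tau$, $\partial_z$, $s\partial_s$, $\mathcal D$ lower the order by $2$, $1$, $0$, $\frac12$ respectively. The same is true on $\omega\mathcal A^\nu$.

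If $f\in\mathcal A^{1/2}$, then $(1+f)^{-1}\in1+\mathcal A^{1/2}$. This follows from the geometric series, whose remainder $(-f)^n/(1+f)$ lies in $\mathcal B^{n/2}$.

Define
$$\mathcal X^\nu=\{h\in\omega\mathcal A^\nu:\ h_s\in\omega\mathcal A^{\nu-2}\},\qquad\mathcal Y^\nu=\omega\mathcal A^{\nu-2}.$$
For $h\in\mathcal X^\nu$ and $h'\in\mathcal X^{\nu'}$, the rules give
$$\mathcal D\cdot\mathcal Dh\in\mathcal Y^{\nu+1},\quad Q(h,h')\in\omega^2\mathcal A^{\nu+\nu'-2},\quad\mathcal Dh\cdot\mathcal Dh'\in\omega^2\mathcal A^{\nu+\nu'-1}. \tag{5.2}$$
By (3.3), $g_0\in X^{a_1,1/2}\subset\mathcal X^0$. By (5.1), $F_0\in\omega^{-1}\mathcal A^0$. By (3.4) and (3.5), $Pg_0-F_0Q_0\in S^{a_0-2,1}\subset\mathcal Y^1$. Together with (5.2), these facts show that
$$\mathcal N(g_0)\in\mathcal Y^1. \tag{5.3}$$

*Step 2: linearization.* We claim that if $g\in g_0+\mathcal X^{1/2}$, $h\in\mathcal X^\nu$ and $\nu\ge\frac12$, then
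$$\mathcal N(g+h)-\mathcal N(g)-Lh\in\mathcal Y^{\nu+1/2}. \tag{5.4}$$
By (5.1), both $D(g)$ and $D(g+h)$ lie in $D_0(1+\mathcal A^{1/2})$. Their reciprocals therefore lie in $D_0^{-1}+\omega^{-2}\mathcal A^{1/2}$. Hence $F(g)$ and $F(g+h)$ lie in $F_0+\omega^{-1}\mathcal A^{1/2}$. Moreover,
$$F(g+h)-F(g)=\frac{2\bar h-F(g)\big(2\operatorname{Re}(\bar gh)+|h|^2\big)}{D(g+h)}\in F_0'h+\omega^{-1}\mathcal A^{\nu+1/2},$$
and $F_0'h\in\omega^{-1}\mathcal A^\nu$. Insert these facts and (5.2) into
$$\begin{aligned}\mathcal N(g+h)-\mathcal N(g)={}&Ph+\mathcal D\cdot\mathcal Dh-F(g+h)\big[2\widetilde Q(g,h)+\widetilde Q(h,h)\big]\\&-\big[F(g+h)-F(g)\big]\widetilde Q(g,g).\end{aligned}$$
This gives (5.4).

*Step 3: iteration.* Let $\nu_j=\frac34+\frac j2$. Suppose that $g_j\in g_0+\mathcal X^{3/4}$ and $\mathcal N(g_j)\in\mathcal Y^{\nu_j}$. By (5.3), this holds for $j=0$.

Modulo $\mathcal Y^{\nu_{j+1}}$, the function $\mathcal N(g_j)$ is a finite sum of terms $Z^p\phi E$, where
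$$E\in S^{a-2,1/2},\qquad a=a_1+\nu_j-p/2\notin\mathbb Z.$$
For each term, let $h\in X^{a,1/2}$ be given by Proposition 6. Let $h_j\in\mathcal X^{\nu_j}$ be the sum of the corresponding functions $-Z^p\phi h$.

The operator $L$ commutes with multiplication by real functions of $\eta$. So $Lh_j+\mathcal N(g_j)\in\mathcal Y^{\nu_{j+1}}$. By (5.4), $g_{j+1}=g_j+h_j$ satisfies $\mathcal N(g_{j+1})\in\mathcal Y^{\nu_{j+1}}$.

*Step 4: summation.* The cutoffs $\chi(R/\epsilon)$ are bounded in $\mathcal B^0$. As in Section 4, for $\epsilon_j\to0$ fast enough,
$$g=g_0+\sum_j\chi(R/\epsilon_j)h_j$$
satisfies $g-g_j\in\omega\mathcal B^{\nu_j}$ for every $j$.

Since $\sigma\ge R^{4\ell}$, the operator $\partial_s$ lowers the order by at most $4\ell$. Comparing $g$ with $g_j$ for one large $j$ gives the first two assertions. It also gives $D(g)\in D_0(1+\mathcal B^{3/4})$. The identities in Step 2, with $g_j$ and $g-g_j$ in place of $g$ and $h$, then show that $\mathcal N(g)-\mathcal N(g_j)\in\mathcal B^{\nu_j-C}$, with $C$ independent of $j$. Letting $j\to\infty$ proves the last assertion. $\square$

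## 6. Proof of Theorem 1

Regard $R$ as a function of $(t,x)$ for $t\le0$:
$$R^4=(|t|+Z^4)^2+z^4+|\zeta|^4.$$
It vanishes exactly on $\{0\}\times\Sigma$. It satisfies $R^2\ge|t|$ and $R(t,x)\ge R(0,x)$.

Call a smooth function on $\{R>0\}$ *tempered* if each of its $(t,x)$-derivatives is $O(R^{-C})$ as $R\to0$, for some $C$ depending on the derivative. Call it *flat* if each derivative is $O(R^N)$ for every $N$.

**Step 1: the local map.** Let $g$ be given by Proposition 9, and put $U_0=\Pi(g,\bar\zeta^m)$. For small $R$ we have $D(g)\asymp\sigma^m$ and $\sigma^m\ge\omega^2$. So $U_0$ is smooth and tempered. By (3.1), $\mathcal E(U_0)$ is flat, and
$$\mathcal H(U_0)\lesssim\frac{\omega^2R^{-2}}{\sigma^m}\le R^{-2}\le\frac1{|t|}. \tag{6.1}$$
Since $|\nabla_xg|\lesssim\omega/R$,
$$|\nabla U_0|\lesssim\sigma^{-m/2}\big(\omega R^{-1}+s^{(m-1)/2}\big)\lesssim R^{-2\ell}\le|t|^{-\ell}. \tag{6.2}$$

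Now take $\eta\in K$, $z=0$ and $\zeta=\lambda(t)\xi$, with $\xi$ bounded. Then $\tau=t$, $c=(-i)^\ell\lambda$, $c_z=0$, $R\asymp|t|^{1/2}$ and $\omega\asymp\lambda^m$. Therefore $g/\lambda^m=(-i)^{\ell m}+O(|t|^{3/8})$, and
$$U_0(t,\lambda\xi,0,\eta)\to\Pi\big((-i)^{\ell m},\bar\xi^{\,m}\big). \tag{6.3}$$

**Step 2: extension to $\mathbb R^d$.** For small $\delta>0$ put
$$\hat c=\prod_{j=1}^\ell(z^2+s+i\alpha_j\tau),\qquad\hat g=\chi(R/\delta)\,g+\big(1-\chi(R/\delta)\big)\hat c^{\,m}.$$
The set $\{t\le0,\ R\le\delta\}$ is compact. Choose a radial $\chi_1\in C_c^\infty(\mathbb R^d)$ equal to $1$ on its spatial projection, and set
$$U_1=\Pi(\hat g,\chi_1\bar\zeta^m).$$
The two arguments do not vanish together when $R>0$:

* If $R\ge\delta$, then $\hat g=\hat c^{\,m}\ne0$.
* If $R<\delta$ and $\zeta\ne0$, the second argument is nonzero.
* If $R<\delta$ and $\zeta=0$, then $\hat g=c^m(1+O(R^{3/4}))\ne0$.

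Thus $U_1$ is smooth on $\{t\le0,\ R>0\}$ and $m$-equivariant. It equals $U_0$ for $R\le\delta/2$, and it equals $e$ outside a fixed ball.

**Step 3: making the error $O(|t|^N)$ everywhere.** For a flat $\mathbb R^3$-valued function $h$ with $|h|\le\frac12$, put
$$U^h=\frac{U_1+h}{|U_1+h|}.$$
Since $U_1$ is tempered, $U^h-U_1$ and $\mathcal E(U^h)$ are flat.

We choose the Taylor series of $h$ at $t=0$ inductively. Suppose $h=\sum_{j=1}^kt^jv_j(x)$ is flat and, for $x\notin\Sigma$ and small $|t|$,
$$\mathcal E(U^h)=t^kf_k(x)+O(t^{k+1}).$$
This holds for $k=0$ with $h=0$.

By flatness, all derivatives of $f_k$ are $O(R(0,x)^N)$ for every $N$. Since $R(0,x)\lesssim\operatorname{dist}(x,\Sigma)$, the function $f_k$ extends smoothly by zero to $\Sigma$. Since $\mathcal E(U^h)\perp U^h$, we have $f_k\perp U_1(0,\cdot)$.

Set $v_{k+1}=-f_k/(k+1)$. The function $t^{k+1}v_{k+1}$ is flat, and adding it to $h$ changes $U^h$ by $t^{k+1}v_{k+1}+O(t^{k+2})$. This cancels the term $t^kf_k$ and completes the induction. All $v_j$ are equivariant and supported in a fixed ball.

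For $\epsilon_j\to0$ fast enough,
$$h=\sum_{j\ge1}\chi(|t|/\epsilon_j)\,t^jv_j$$
is flat, satisfies $|h|\le\frac12$, and has the chosen Taylor series. Put $U=U^h$. Then $\mathcal E(U)$ is supported in a fixed ball, has bounded derivatives of every order on $[-1,0)\times\mathbb R^d$, and vanishes to infinite order at $t=0$ for $x\notin\Sigma$. By Taylor's theorem,
$$\|\mathcal E(U)(t)\|_2\le C_N|t|^N\quad\text{for every }N.$$

**Step 4: conclusion.** The map $U$ is tempered and equals $e$ outside a ball. Since $R^2\ge|t|$, we have $\|U-e\|_{H^k}\le C_k|t|^{-C_k}$. Since $U-U_1$ is flat, and in view of (2.1), $U$ satisfies
$$\mathcal H(U)\lesssim|t|^{-1},\qquad|\nabla U|\lesssim|t|^{-\ell}$$
on all of $\mathbb R^d$, and it has the limit (6.3).

Proposition 3 now gives an $m$-equivariant solution $u\in C([T,0);H_e^\infty)$ with $\|u-U\|_{H^k}=O(|t|^N)$ for all $k,N$.

Assertion 2 and the upper bound in assertion 1 follow from the same properties of $U$. The limit in assertion 2 is nonconstant. So $u(t)$ has oscillation bounded below in the ball of radius $\lambda(t)$ about each point of $\Sigma$. This gives the lower bound in assertion 1, in every neighbourhood of every point of $\Sigma$.

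Finally, $U$ is smooth up to $t=0$ away from $\Sigma$. Hence all spatial derivatives of $u$ extend continuously there, and by (1.1) so do all time derivatives. This proves assertion 3. $\blacksquare$
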